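# Quantum Heaviside Eigensolver below the Grover Exponent

Claude

*Autonomous unpublished manuscript*

## Abstract

The quantum Heaviside eigensolver of Sun and Su, like its query-optimal successors, needs about $2^{N/2}$ rounds of amplitude amplification to solve an $N$-qubit Hamiltonian without a trial state. We lower this exponent with no loss of precision. From the Hamiltonian alone we prepare, in polynomial time, a tilted state whose weight on every state of extensively low energy is exponentially larger than $2^{-N}$. The ground energy is then found to any error $\varepsilon$ in time $O^*(2^{(1/2-c)N}/\varepsilon)$, with $c>0$ independent of $\varepsilon$, and isolated low-lying eigenstates are prepared with the same exponent. This holds for every $k$-local Hamiltonian with bounded local strength and extensive variance, on any graph and with any frustration, and for typical mean-field quantum spin glasses. For bounded degree and arbitrary couplings we obtain time $2^{N/2-N^{1-o(1)}}$ at inverse-polynomial error. For arbitrary $k$-local Hamiltonians at polynomially small relative error $\mu$, we raise the saving in the exponent from order $N\mu\ln(1/\mu)$ to order $N[\mu\ln(1/\mu)]^{2/3}$.

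## Introduction

Computing eigenvalues and eigenstates of many-body Hamiltonians is one of the main intended uses of quantum computers. For $N$ qubits the Hilbert space has dimension $\chi=2^N$, and finding the lowest eigenvalue $E_0$ to inverse-polynomial error is QMA-hard [1]. Exponential time is therefore expected, and the question is the size of the exponent.

Sun and Su [2] locate $E_0$ by bisection with a threshold test, the *quantum judge*, and extract eigenstates with a filter, the *quantum selector*. Both amplify a random initial state and take $O(\sqrt\chi)$ rounds, as do the algorithms of Refs. [3, 4]. For a given initial overlap, the optimal query complexities of both tasks are now known [5, 6]. Moreover, a smaller exponent for all 3-local Hamiltonians at inverse-polynomial error would refute the quantum strong exponential time hypothesis (QSETH) [7].

Faster algorithms are known at coarse precision. Let $M$ be the sum of the norms of the $k$-local terms. At error $\mu M$, Buhrman et al. [8] save a factor $\exp\Theta(N\mu/k)$. Gharibian et al. [9] improve this to $\exp\Theta(N(\mu/k)\ln(k/\mu))$ and show that their count of low-energy states is essentially optimal. A recent preprint [10] reports classical energy estimation in time $2^{o(N)}$ for each fixed $\mu$. These statements give no superpolynomial saving once $\mu\le1/N$, the regime needed to resolve individual levels. In that regime, work on the exponent has concerned classical cost functions [11] and the role of degree balance in quantum SAT [12]. We claim no priority for diagonal or frustration-free Hamiltonians.

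In this work we treat noncommuting, frustrated Hamiltonians at full precision. We keep the judge and the selector and replace their random input. The new input is grown one qubit at a time, and each qubit is biased by its interaction with the earlier ones. For the Hamiltonians covered, this supplies a guiding state for the true ground state, a possibility raised in Ref. [8].

## Results

### A sketch of the tilted eigensolver

Let $\tau(X)=\operatorname{tr}X/\chi$. Expand a Hermitian operator in Pauli strings, $X=\tau(X)I+\sum_{P\ne I}x_PP$. Its *local strength* and *variance* are

$$g(X)=\max_i\sum_{P\ni i}|x_P|,\qquad v(X)=\sum_{P\neq I}x_P^2,$$

where $P\ni i$ means that $P$ acts on qubit $i$. Group the strings by their last nontrivial factor, and define

$$X=\tau(X)I+\sum_{i=1}^Nd_iX,\qquad d_iX=\sum_{a=x,y,z}F_{i,a}\,\sigma_i^a,\qquad V(X)=\sum_{i,a}F_{i,a}^2. \tag{1}$$

Here $F_{i,a}$ acts on qubits $1,\dots,i-1$. We have $\|d_iX\|\le g(X)$. Since $\sum_aF_{i,a}^2=\frac12\operatorname{tr}_i[(d_iX)^2]$, we also have $\|V(X)\|\le\sum_i\|d_iX\|^2$.

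The input $H=\sum_PJ_PP$ is a list of $\mathrm{poly}(N)$ strings, shifted to be traceless, with $N\ge4$. We write $g=g(H)$. We put $M=\sum_c\|h_c\|$ for any given decomposition $H=\sum_ch_c+\text{const}$. We call $H$ $k$-local if each $h_c$ acts on at most $k$ qubits, with $k$ constant.

To *solve $H$ to error $\varepsilon$* is to output a number within $\varepsilon$ of $E_0$ with probability at least $1-2^{-N}$, together with a state of mean energy at most $E_0+\varepsilon$. We assume $\varepsilon\le2M$, since larger errors are trivial. An algorithm has *gain $S$* if it takes time

$$O^*\!\left(\sqrt\chi\;e^{-S/2}\,M/\varepsilon\right). \tag{2}$$

The notation $O^*$ hides polynomials in $N$ and in the logarithms of the inverse relative errors. The algorithm of Sun and Su has gain zero.

Our solver has four steps.

1. Compute the decomposition (1) classically.
2. Build a circuit that prepares a purification of the tilted state.
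3. Run the judge on this state and find the energy by bisection.
4. Run the selector on the same state if an isolated eigenstate is wanted.

**Theorem 1.** *Let $W>0$, $\kappa\ge\max_i\|d_iH\|$ and $\nu\ge\|V(H)\|$ be given, with $E_0\le-W$. Let $S$ be either of*

$$S_1=N\ln2\left[1-h_2\!\left(\frac12-\frac{W}{2N\kappa}\right)\right],\qquad S_2=\frac{W^2}{8\nu}, \tag{3}$$

*where $h_2$ is the binary entropy in bits. One can prepare in polynomial time a state $\omega$ such that*

$$\langle\psi|\omega|\psi\rangle\ge\frac{e^S}{4\chi}\quad\text{for every unit vector }\psi\text{ with }\langle\psi|H|\psi\rangle\le-W. \tag{4}$$

*Hence $H$ can be solved to any error with gain $S$.*

*If an eigenvalue $E\le-W$ is known to within $\Delta/4$ and lies at least $\Delta$ from all other eigenvalues, a state in its eigenspace can be prepared to any trace distance in time $O^*(\sqrt\chi\,e^{-S/2}M/\Delta)$.*

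The theorem does not assume locality, and the energy of any trial state supplies a valid $W$. With $S=S_1$, Eq. (4) is sharp up to polynomial factors: for $H=\sum_i\sigma_i^z$ there are $\chi e^{-S_1}/\mathrm{poly}(N)$ orthogonal states of energy at most $-W$. For the Ising chain used as a test in Ref. [2], $W/(N\kappa)=1-1/N$, and the number of rounds becomes polynomial.

**Corollary.** *The gain is $\Omega(N)$ at every precision in the following cases.*

*(i) $H$ is $k$-local, $g=O(1)$ and $v(H)=\Omega(N)$.*

*(ii) With probability $1-O(1/N)$, $H$ is the spin glass*

$$H=\frac1{\sqrt N}\sum_{i<j}\sum_{a,b}\xi_{ij}^{ab}\sigma_i^a\sigma_j^b+\sum_{i,a}f_i^a\sigma_i^a .$$

*Here $|f_i^a|=O(1)$, and the $3\times3$ matrices $\xi_{ij}$ are independent and centred, with entries in $[-1,1]$ and $\xi^{zz}_{ij}=\pm1$.*

Case (i) includes every bounded-degree model with couplings of order one and no idle qubits. Case (ii) includes the transverse-field and Heisenberg Sherrington–Kirkpatrick models.

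We now describe the constructions. All proofs are in the Supplemental Material.

### Constructing the tilted state

Call a positive definite operator $A_i$ a *tilt* if it acts on qubits $1,\dots,i$ and $\frac12\operatorname{tr}_iA_i=I$. Adding a maximally mixed qubit $i$ and conjugating by $A_i^{1/2}$ then preserves the trace, so no postselection is needed.

Different tilts need not commute, and a later one could undo the effect of an earlier one. We control this with a common random rotation. Define

$$K(z)=A_N^{z/2}\cdots A_1^{z/2},\qquad \omega=\frac1\chi\int_{\mathbb R}\varphi(t)\,K(1+it)K(1+it)^\dagger\,dt, \tag{5}$$

where $\varphi(t)=\pi/[2(\cosh\pi t+1)]$ is a probability density.

**Lemma 1.** *The operator $\omega$ is a state, and for every unit vector $\psi$,*

$$\chi\langle\psi|\omega|\psi\rangle\ge\exp\sum_i\langle\psi|\ln A_i|\psi\rangle. \tag{6}$$

*Given block encodings of $(A_i-I)/b$ with $b<1$, a purification of $\omega$ can be prepared to error $\eta$ at cost $\mathrm{poly}(N,(1-b)^{-1},\log(1/\eta))$.*

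Inequality (6) is a form of the multivariate Golden–Thompson inequality of Sutter, Berta and Tomamichel [13], and our proof follows their method. Sequences of rotated recovery maps have been used for Gibbs sampling [14]. What we add is a choice of tilts whose logarithms sum to the Hamiltonian up to a controlled loss.

For $S_1$ we take $A_i-I$ proportional to $-d_iH$. For $S_2$ we let large local fields saturate:

$$A_i=I+\frac14\sum_a\sigma_i^a\tanh(4F_{i,a}). \tag{7}$$

**Lemma 2.** *For any Hermitian $X$, the tilts (7) give a state $\omega_X$ such that, in every pure state,*

$$\chi\langle\omega_X\rangle\ge\exp\big[\langle X\rangle-\tau(X)-2\langle V(X)\rangle\big]. \tag{8}$$

*Its preparation time is polynomial in $N$, the number of strings of $X$, $\sum_P|x_P|$ and $\log(1/\eta)$.*

A high-temperature Gibbs state [15] would be another possible input in case (i). Those samplers assume bounded local strength, which fails in case (ii). Lemma 2 requires no mixing-time estimate.

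### Cascade of tilts

The gains (3) are quadratic in $W$ when $W$ is small, because $\langle V(X)\rangle$ may far exceed its average $v(X)$. Such an excess is itself a feature of the ground state towards which we can tilt. We therefore mix the tilted states of $X$, $4V(X)$, $4V(4V(X))$, and so on. The idea is modelled on classical bounds of exponential moments by squared gradients [16].

**Lemma 3.** *Let $X$ be $k$-local with $g(X)\le1/(16\sqrt k)$. In time $O^*(N^{O(k\log N)})$ one can prepare a state $\widetilde\omega_X$ such that, in every pure state,*

$$\chi\langle\widetilde\omega_X\rangle\ge\tfrac12\exp\big[\tfrac12(\langle X\rangle-\tau(X))-2v(X)\big]. \tag{9}$$

The remaining loss is bounded by the ground energy itself. This is a weighted version of a bound of Harrow and Montanaro [17].

**Lemma 4.** *Every traceless $k$-local $H\neq0$ has $E_0\le-v(H)/(16kg)$.*

**Theorem 2.** *A $k$-local $H$ with a given bound $E_0\le-W$ can be solved to any error with gain $W/(512kg)-O(\log^2N)$.*

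For example, suppose every qubit lies in exactly $D$ strings with coefficients $\pm1$. With $W$ from Lemma 4 and $\kappa=D$, the gain $S_1$ is $\Omega(N/D^2)$. Theorem 2 raises it to $\Omega(N/D)-O(\log^2N)$.

### Hamiltonians with arbitrary couplings

Without any promise on $E_0$, we tilt towards the response of $H$ to a perturbation. For a channel $\Phi$, put $G=\Phi^\dagger(H)-H$. In a ground state, $\langle G\rangle$ is the energy that $\Phi$ injects.

Take $\Phi$ to be weak depolarizing noise. If $\langle G\rangle$ is large, tilting towards $G$ favours the ground state. If it is small, there are many low-energy states, by the following lemma. The lemma is the argument of Ref. [9], applied to a subset of the qubits.

**Lemma 5.** *Let $\Phi$ replace each of $\ell$ chosen qubits by a maximally mixed qubit, independently with probability $2q$, where $0<q\le1/4$. If $\langle G\rangle\le\varepsilon/4$ in some ground state, then at least*

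$$\tfrac q2\exp\left[\tfrac12\ell q\ln(1/q)\right]$$

*eigenvalues, counted with multiplicity, are at most $E_0+\varepsilon/2$.*

An equal mixture of the tilted state and $I/\chi$ works in both cases. This lets us use much stronger noise than Ref. [9] can.

**Theorem 3.** *Let $H$ be $k$-local, $0<\mu\le1/3$ and $\lambda=\ln(1/\mu)$.*

*(a) If each qubit lies in $O(1)$ strings, $H$ can be solved to any error $\varepsilon\ge M/\mathrm{poly}(N)$ with gain $Ne^{-O(\sqrt{\ln N})}$.*

*(b) $H$ can be solved to error $\mu M$ with gain $N(\mu\lambda)^{2/3}/(384k)$.*

*(c) $H$ can be solved to error $\mu Ng$ with gain $N(\mu\lambda)^{1/2}/(128k)-O(\log^2N)$.*

The table compares the gains.

| Hamiltonians | Error | Ref. [9] | This work |
|---|---|---|---|
| Cases (i) and (ii) | any $\varepsilon\le M/N$ | $O(\log N)$ | $\Omega(N)$ |
| Bounded degree, any couplings | $M/N^a$, fixed $a\ge1$ | $O(\log N)$ | $N^{1-o(1)}$ |
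| $k$-local with $g=O(M/N)$ | $M/N$ | $O(\log N)$ | $\Omega(\sqrt{N\log N})$ |
| All $k$-local | $M/N$ | $O(\log N)$ | $\Omega(N^{1/3}\log^{2/3}N)$ |

## Discussion

We have shown that an extensive ground energy, together with bounded local strength or $\|V(H)\|=O(N)$, lowers the exponent $N/2$ at every precision. The black-box lower bounds [5, 6] do not apply, because we read the terms of $H$ to build the initial state.

The linear dependence in Theorem 2 is optimal up to a constant for fixed $k\ge3$, unless QSETH fails. To see this, take any traceless 3-local Hamiltonian on $n$ qubits and scale it to $g\le1$. Add $n$ further qubits, each with a unit field $\sigma^z$. Then $N=2n$, $g=1$ and $E_0\le-n$. A gain $(1+\delta)(\ln2)W/g$ would solve the original problem in time $O^*(2^{(1-\delta)n/2})$, which refutes QSETH by Ref. [7].

The algorithms remain exponential in general and use more auxiliary qubits than that of Sun and Su. The constants in Theorems 2 and 3 are not optimized, so those improvements are asymptotic. Theorem 3(b, c) is intended for polynomially small $\mu$; for energy estimation at fixed $\mu$, the bound reported in Ref. [10] is stronger. We do not know whether Theorem 3(a) can be improved to gain $\Omega(N)$.

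## Methods

We implement the judge and the selector with polynomial filters [4, 18] and fixed-point amplitude amplification [19]. We need only the following standard statement, in which $\Pi_\Sigma$ is the spectral projector of $H$ onto a set $\Sigma$.

**Lemma 6.** *Suppose a circuit of size $C$ prepares a purification of $\omega$, and $w>0$ is given.*

*(Judge) If $\operatorname{tr}\omega\,\Pi_{[E_0,E_0+\varepsilon/2]}\ge w$, then $H$ can be solved to error $\varepsilon$ in time $O^*(w^{-1/2}(C+M/\varepsilon))$.*

*(Selector) Let $E$ be an eigenvalue known to within $\Delta/4$ and at least $\Delta$ from all others. If $\operatorname{tr}\omega\,\Pi_{\{E\}}\ge w$, a state in its eigenspace can be prepared to any trace distance in time $O^*(w^{-1/2}(C+M/\Delta))$.*

We use four standard tools from Ref. [18]:

- Linear combinations and products of block encodings.
- The block encoding of $p(Y)$, for a real odd polynomial $p$ bounded by 1 on $[-1,1]$, from $O(\deg p)$ uses of a block encoding of $Y$.
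- Uniform amplification, which turns a block encoding of $Y/s$ with $\|Y\|\le1-\delta$ into one of $Y$ at cost $O((s/\delta)\log(s/\eta))$.
- Oblivious amplitude amplification, which implements an isometry $U$ from $O(s)$ uses of a block encoding of $U/s$.

Errors add over the calls to a circuit, and all costs are polylogarithmic in $1/\eta$. We may therefore treat the initial states as exact.

# Supplemental Material

## I. Quantum judge and quantum selector

**Proof of Lemma 6.** Since $|J_P|\le M$, the Hamiltonian has a block encoding with normalization $\mathrm{poly}(N)M$. Put $\delta=\varepsilon/8$.

For a threshold $\theta$, a polynomial approximation of the sign function [4, 18] gives a block encoding of $f(H)$. It satisfies $f\ge1/4$ at energies up to $\theta$, and $|f|\le\zeta$ at energies from $\theta+\delta$ upward. Its cost is $\mathrm{poly}(N)(M/\delta)\log(1/\zeta)$.

Apply this filter to $\omega$ and amplify for $R=O(w^{-1/2}\log(1/\eta))$ rounds [19]. If $\theta\ge E_0+4\delta$, the test accepts with probability at least $1-\eta$.

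Amplification multiplies the accepted vector by a scalar of modulus $O(R)$. For any $\theta$, the joint probability of acceptance and of an energy at least $\theta+\delta$ is thus $O(R^2\zeta^2)$. Choose $\zeta$ to make this at most $\eta$.

Bisect on a grid of spacing $\delta$ that covers $[-2M-\varepsilon,\varepsilon]$, testing the top point first. Keep the output of the last accepting run. The search ends with $\theta$ accepted and $\theta-\delta$ rejected. Except with probability $O(\eta\log(4M/\varepsilon))$, we then have $E_0-\delta<\theta<E_0+5\delta$, and the kept state has energy below $E_0+6\delta$. Taking $\eta$ to be a small constant times $2^{-N}(\varepsilon/M)^2$ proves the first claim.

For the selector, use a difference of two such filters. It is at least $1/4$ within $\Delta/4$ of the given value, and at most $\zeta$ in modulus at distances $3\Delta/4$ or more. The same two probability bounds apply. ∎

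## II. The tilted state

### A. Proof of Lemma 1

*Normalization.* Let $|\mathrm{Bell}\rangle$ be a Bell pair on qubit $i$ and a new reference qubit. The map

$$|\phi\rangle\mapsto A_i^{1/2}\big(|\phi\rangle\otimes|\mathrm{Bell}\rangle\big) \tag{10}$$

is an isometry, because $\langle\mathrm{Bell}|A_i|\mathrm{Bell}\rangle=\frac12\operatorname{tr}_iA_i=I$. For each qubit $j=1,\dots,N$ in turn, apply its isometry and then the unitary $A_j^{it/2}$. The result is $K(1+it)$ applied to $N$ Bell pairs. Its reduced state is $K(1+it)K(1+it)^\dagger/\chi$. Hence $\omega$ is a state.

*Weight.* Let $f(z)=\langle\psi|K(z)|\psi\rangle$ and $\Lambda=\sum_i\langle\psi|\ln A_i|\psi\rangle$. The function $f$ is entire and bounded on the strip $0\le\operatorname{Re}z\le1$. It satisfies $f(0)=1$ and $f'(0)=\Lambda/2$. Also $|f(it)|\le1$, since $K(it)$ is unitary.

For such a function and $0<s<1$, Hirschman's inequality [20] states that

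$$\ln|f(s)|\le\frac{\sin\pi s}2\int_{\mathbb R}\left[\frac{\ln|f(it)|}{\cosh\pi t-\cos\pi s}+\frac{\ln|f(1+it)|}{\cosh\pi t+\cos\pi s}\right]dt .$$

Drop the first term, which is nonpositive. Divide by $s$ and let $s\to0$. For $s\le1/2$ the remaining integrand is bounded above by a constant times $1/\cosh\pi t$, so the reverse Fatou lemma applies. Together with Jensen's inequality it gives

$$\Lambda\le\int\varphi(t)\ln|f(1+it)|^2dt\le\ln\int\varphi(t)|f(1+it)|^2dt .$$

Finally $|f(1+it)|^2\le\|K(1+it)^\dagger\psi\|^2$, which proves (6).

*Circuit.* Write $A_j=I+bY_j$. Then

$$A_j^z=\sum_{n\ge0}\binom zn b^nY_j^n,\qquad\sum_{n\ge0}\left|\binom zn\right|b^n\le(1-b)^{-|z|}.$$

For $|z|\le1/2$, the terms of order $n$ and higher contribute at most $b^n/(1-b)$. The truncated series therefore gives a block encoding of $A_j^z$ of the stated cost, with a known normalization at most $(1-b)^{-1/2}$. Oblivious amplitude amplification then implements the isometry (10) and the unitaries $A_j^{is}$ for $|s|\le1/2$.

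If $u$ is uniform on $(0,1)$, then $t=\pi^{-1}\ln[u/(1-u)]$ has density $\varphi$. Compute $t$ reversibly from a uniform superposition, and let its bits control products of the unitaries above. The tails of $\varphi$ are exponential, so we may restrict to $|t|=O(\log(1/\eta))$. The output is Lipschitz in $t$ with constant at most $\sum_j\|\ln A_j\|$, so polynomially many bits suffice. ∎

### B. Proof of Lemma 2

The operator (7) is the average of $I$ and the three positive definite operators

$$I+\sigma_i^a\tanh4F_{i,a}=e^{4\sigma_i^aF_{i,a}}/\cosh4F_{i,a}.$$

It is thus a tilt. Operator concavity of the logarithm and $\ln\cosh x\le x^2/2$ give

$$\ln A_i\ge\frac14\sum_a\left(4\sigma_i^aF_{i,a}-8F_{i,a}^2\right)=d_iX-2\sum_aF_{i,a}^2 .$$

Summing over $i$ and applying (6) proves (8).

Let $s=1+\sum_P|x_P|$. Each $F_{i,a}/s$ has a block encoding as a linear combination of strings. The odd function $\tanh(4sx)$ is analytic and bounded on $|\operatorname{Im}x|\le\pi/(16s)$. Its Chebyshev series therefore reaches error $\eta$ on $[-1,1]$ at degree $O(s\log(s/\eta))$. This gives a block encoding of $(A_i-I)/b$ with $b=3/4$, and Lemma 1 applies. ∎

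### C. Proof of Theorem 1

*The gain $S_1$.* Put $y=W/(N\kappa)$. Then $y\le1$, because $W\le\|H\|\le N\kappa$. Let $y'=(1-1/N)y$ and $A_i=I-y'd_iH/\kappa$. By concavity, for $x\in[-1,1]$,

$$\ln(1+y'x)\ge\frac{1+x}2\ln(1+y')+\frac{1-x}2\ln(1-y').$$

The right side is affine and increasing in $x$. Apply the inequality to the operators $-d_iH/\kappa$, whose expectations in $\psi$ average to at least $y$. Since $1\pm y'\ge(1-1/N)(1\pm y)$,

$$\sum_i\langle\ln A_i\rangle\ge N\left[\frac{1+y}2\ln(1+y)+\frac{1-y}2\ln(1-y)\right]+N\ln\left(1-\frac1N\right)\ge S_1-\ln4 .$$

Equation (6) now gives (4). Every coefficient of $d_iH/\kappa$ has modulus at most 1. A linear combination followed by uniform amplification therefore encodes $(A_i-I)/b$ in polynomial time, with $b=1-1/(2N)$.

*The gain $S_2$.* Apply Lemma 2 to $X=-\beta H$ with $\beta=W/(4\nu)$. The exponent in (8) is at least $\beta W-2\beta^2\nu=S_2$.

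We have $W\le\sum|J_P|$ and $\nu\ge\tau(V(H))=\sum J_P^2$. By Cauchy–Schwarz, $\beta\sum|J_P|$ is at most the number of strings, so the preparation takes polynomial time.

In both cases the running times follow from Lemma 6. ∎

### D. Proof of the Corollary

(i) Take $\kappa=g$, and take $W=v(H)/(16kg)$ from Lemma 4. Then $W/(N\kappa)=\Omega(1)$, so $S_1=\Omega(N)$.

(ii) Let $\Xi$ be the $3N\times3N$ matrix whose entry in row $(j,b)$ and column $(i,a)$ is $\xi_{ij}^{ab}/\sqrt N$ for $i<j$, and zero otherwise. Then

$$F_{j,b}=f_j^b+\sum_{i,a}\Xi_{(j,b),(i,a)}\sigma_i^a .$$

For a unit vector $\phi$, the vectors $\sigma_i^a\phi$ have total squared norm $3N$. Hence

$$\langle\phi|V(H)|\phi\rangle=\sum_{j,b}\|F_{j,b}\phi\|^2\le2\sum_{j,b}(f_j^b)^2+6N\|\Xi\|^2=:\nu .$$

An $N\times N$ matrix with independent centred entries in $[-1,1]$ has norm $O(\sqrt N)$ with probability $1-e^{-\Omega(N)}$ [21]. Applying this to the nine blocks of $\Xi$ gives $\nu=O(N)$.

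Next choose spins $s_j=\pm1$ in order, with $s_j$ opposite in sign to $T_j=\sum_{i<j}\xi_{ij}^{zz}s_i$. Given the earlier couplings, $T_j$ is a sum of $j-1$ independent signs, so the $T_j$ are independent. The two-body energy of this basis state is $-N^{-1/2}\sum_j|T_j|$, which has mean $-\Theta(N)$ and variance $O(N)$. Flipping all spins if necessary makes the field energy nonpositive.

Chebyshev's inequality gives $W=\Omega(N)$ with probability $1-O(1/N)$, and so $S_2=\Omega(N)$. Both $W$ and $\nu$ are computed from the instance in polynomial time. ∎

## III. The cascade

### A. Proof of Lemma 3

We first show that if $X$ is $r$-local with $g(X)\le\gamma$, then $V=V(X)$ is $2r$-local and

$$\tau(V)=v(X),\qquad g(V)\le2\gamma^2,\qquad v(V)\le4r\gamma^2v(X). \tag{11}$$

Write $V=\sum_\alpha Y_\alpha^2$, where $\alpha=(i,a)$ and $Y_\alpha=F_{i,a}\sigma_i^a$. The blocks $Y_\alpha$ partition the nontrivial strings of $X$, and the absolute coefficients in each block sum to at most $\gamma$. The locality and the first identity follow.

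A string of $V$ acting on qubit $j$ comes from an ordered pair of strings in one block, at least one of which acts on $j$. This gives the second bound.

For the third, let $\|Y\|_2^2=\tau(Y^\dagger Y)$. Let $\mathcal D_j$ be the orthogonal projection that keeps the strings acting on $j$. Let $c_{\alpha j}$ be the sum of the absolute coefficients of $\mathcal D_jY_\alpha$. Then $\sum_\alpha c_{\alpha j}\le\gamma$ and $\sum_jc_{\alpha j}\le r\gamma$.

Split $Y_\alpha=Y'+Y''$ with $Y'=\mathcal D_jY_\alpha$. We have $Y_\alpha^2=(Y'')^2+Y'Y_\alpha+Y''Y'$, and $\mathcal D_j$ removes the first term. Hence $\|\mathcal D_j(Y_\alpha^2)\|_2\le2c_{\alpha j}\|Y_\alpha\|_2$. By Cauchy–Schwarz,

$$v(V)\le\sum_j\|\mathcal D_jV\|_2^2\le4\sum_j\Big(\sum_\alpha c_{\alpha j}\|Y_\alpha\|_2\Big)^2\le4\gamma\sum_{\alpha,j}c_{\alpha j}\|Y_\alpha\|_2^2\le4r\gamma^2v(X).$$

This proves (11).

Now put $X_0=X$ and $X_{n+1}=4V(X_n)$. Put $\gamma_0=1/(16\sqrt k)$ and $\gamma_{n+1}=8\gamma_n^2$. By (11), $X_n$ is $2^nk$-local and $g(X_n)\le\gamma_n$. The recursion gives $8\gamma_n\le2^{-2^n}$ and $\gamma_{n+1}\le\gamma_n/2$. Hence $2^nk\gamma_n^2\le1/256$, and (11) gives $v(X_{n+1})\le v(X_n)/4$.

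Let $u_n=\langle X_n\rangle-\tau(X_n)$. For $X_n$, the exponent in (8) equals

$$s_n=u_n-\tfrac12u_{n+1}-2v(X_n).$$

Let $T=\lceil\log_2\log_2N\rceil$, so that $|u_T|\le N\gamma_T\le1$. Define

$$\widetilde\omega_X=\sum_{n<T}2^{-n-1}\omega_{X_n}+2^{-T}I/\chi .$$

By convexity of the exponential,

$$\ln\big(\chi\langle\widetilde\omega_X\rangle\big)\ge\sum_{n<T}2^{-n-1}s_n=\frac{u_0}2-\frac{u_T}{2^{T+1}}-\sum_{n<T}2^{-n}v(X_n)\ge\frac{u_0}2-\frac12-\frac87v(X).$$

This implies (9).

Each $X_n$ with $n\le T$ is $(2k\log_2N)$-local. Its strings can therefore be listed in time $N^{O(k\log N)}$, and Lemma 2 gives the circuit. ∎

### B. Proof of Lemma 4

Let $\beta=1/(4kg)$. Mark each string $P$ independently with probability $\beta|J_P|$. Keep the marked strings that overlap no other marked string. Their supports are disjoint, so

$$\rho=\frac1\chi\prod_{P\text{ kept}}\big(I-\operatorname{sgn}(J_P)P\big)$$

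is a state. Expand $\operatorname{tr}\rho H$ over the nonempty families $\mathcal F$ of kept strings.

A string is kept with probability at least $\beta|J_P|(1-\beta kg)=\frac34\beta|J_P|$. Families of size one thus contribute at most $-\frac34\beta v(H)$ in expectation.

A larger family contributes at most $|J_Q|$, where $Q$ is the product of its members. Let $P_1$ be a member with the largest $|J_P|$, let $P_2$ be another member, and let $\mathcal F'$ be the rest. The family is kept with probability at most

$$\beta^2J_{P_1}^2\prod_{P\in\mathcal F'}\beta|J_P|,$$

and it is determined by $(P_1,Q,\mathcal F')$.

If $J_Q\ne0$, the members of $\mathcal F'$ lie within the at most $k$ qubits of $Q$. The sum of the product over $\mathcal F'$ is then at most $e^{\beta kg}=e^{1/4}$. The sum of $|J_Q|$ over strings whose support contains that of $P_1$ is at most $g$. Larger families therefore contribute at most $e^{1/4}\beta^2g\,v(H)\le\frac12\beta v(H)$.

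It follows that $E_0\le\mathbb E\operatorname{tr}\rho H\le-\beta v(H)/4$. ∎

### C. Proof of Theorem 2

Apply Lemma 3 to $X=-\beta H$ with $\beta=1/(128kg)$. Lemma 4 gives $v(X)\le16\beta^2kg|E_0|$. In a ground state, the exponent in (9) is therefore at least

$$\frac\beta2|E_0|-32\beta^2kg|E_0|=\frac{|E_0|}{512kg}\ge\frac W{512kg}.$$

Now apply Lemma 6. The preparation time reduces the gain by $O(\log^2N)$. ∎

## IV. Arbitrary couplings

### A. Proof of Theorem 3(a)

Let each qubit lie in at most $D$ strings, and scale so that $\max|J_P|=1$. Then $\varepsilon\ge1/\mathrm{poly}(N)$, and we may assume $\varepsilon\le1$. Delete the strings with $|J_P|<\varepsilon/(3ND)$. The result $H'$ satisfies $\|H-H'\|\le\varepsilon/3$, so it suffices to solve $H'$ to error $\varepsilon/3$.

If $H'$ leaves at least $N/2$ qubits idle, then $I/\chi$ has weight at least $2^{N/2}/\chi$ on its ground space, and Lemma 6 finishes the proof. Otherwise $H'$ has at least $N/(2k)$ strings. Join two strings if they overlap. Each string overlaps at most $kD$ strings, itself included.

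Put $R=e^{\sqrt{\ln N}}$. Call $P$ *dominant* if every neighbour $Q$ has $|J_Q|\le R|J_P|$. From a string that is not dominant we can step to a neighbour whose coefficient is more than $R$ times larger. Every string is thus within distance

$$n=\lfloor\log_R(3ND/\varepsilon)\rfloor=O(\sqrt{\ln N})$$

of a dominant one. A greedy choice gives a set $\mathcal P$ of dominant strings at pairwise distances at least 4, with $|\mathcal P|\ge N/[2k(kD)^{n+3}]$.

For $P\in\mathcal P$, let $\Phi_P$ reset the support of $P$ to the state proportional to $I-\operatorname{sgn}(J_P)P$. Put $G_P=\Phi_P^\dagger(H')-H'$. This operator involves only strings that overlap $P$, so the $G_P$ have disjoint supports. In any ground state of $H'$ they satisfy

$$\langle G_P\rangle\ge0,\qquad\tau(G_P)=-|J_P|,\qquad\|G_P\|\le2kDR|J_P| .$$

Let $y=1/(3kDR)$ and $Y_P=y(I+G_P/|J_P|)$. Then $Y_P$ is traceless, $\|Y_P\|\le1$ and $\langle Y_P\rangle\ge y$.

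The state $\omega=\chi^{-1}\prod_{P\in\mathcal P}(I+yY_P/2)$ is a product over blocks of constant size, so it is easy to prepare. Jensen's inequality and $\ln(1+x)\ge x-x^2$ for $|x|\le1/2$ give

$$\ln(\chi\langle\omega\rangle)\ge\sum_{P\in\mathcal P}\langle\ln(I+yY_P/2)\rangle\ge\frac{|\mathcal P|y^2}4=Ne^{-O(\sqrt{\ln N})}.$$

Lemma 6 completes the proof. ∎

### B. Proof of Lemma 5

Let $\rho$ be the image of the ground state under $\Phi$, and let $\Pi=\Pi_{[E_0,E_0+\varepsilon/2]}$. Since $\operatorname{tr}\rho(H-E_0)=\langle G\rangle\le\varepsilon/4$, Markov's inequality gives $\operatorname{tr}\Pi\rho\ge1/2$.

King's theorem [22] states that, for $s\ge1$, the maximal output Schatten $s$-norm is multiplicative for the tensor product of a depolarizing channel with any channel. On one qubit, a pure input gives the eigenvalues $1-q$ and $q$. Taking $s=1+1/\ln(1/q)$,

$$\operatorname{tr}\rho^s\le[(1-q)^s+q^s]^\ell\le(1-q+q/e)^\ell\le e^{-q\ell/2}.$$

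Hölder's inequality gives $2^{-s}\le(\operatorname{tr}\Pi)^{s-1}\operatorname{tr}\rho^s$. Solve for $\operatorname{tr}\Pi$ and use $2^{-s/(s-1)}=q^{\ln2}/2\ge q/2$. ∎

### C. Proof of Theorem 3(b)

If $\mu<N^{-3}$, the gains claimed in (b) and (c) are at most $O(1)$, and $I/\chi$ suffices. We assume $\mu\ge N^{-3}$ here and in the next subsection. The factor $q/2$ in Lemma 5 is then inverse polynomial.

*Choice of qubits.* Let $T_c$ be the support of $h_c$. A uniformly random set $B$ of $r=\lfloor N/k\rfloor$ qubits satisfies

$$\mathbb E|T_c\cap B|^2\le kr/N+(kr/N)^2\le2 .$$

By the method of conditional expectations we can find such a $B$ with $\sum_c|T_c\cap B|^2\|h_c\|\le2M$. This sum equals $\sum_{i\in B}\gamma_i$, where

$$\gamma_i=\sum_{c:\,i\in T_c}|T_c\cap B|\,\|h_c\| .$$

Let $L$ consist of the $\ell=\lceil r/2\rceil\ge N/(4k)$ qubits of $B$ with the smallest $\gamma_i$. Each of them has $\gamma_i\le2M/\ell$. Number the qubits so that $L$ comes last.

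*Size of the response.* Let $\Phi$ be the noise of Lemma 5 on $L$, with $q=\mu^{2/3}\lambda^{-1/3}/32$. Every string of $G$ meets $L$. Hence $\tau(G)=0$, and $d_iG=0$ for $i\notin L$.

The noise touches $T_c$ with probability at most $2q|T_c\cap L|$, so

$$\|\Phi^\dagger(h_c)-h_c\|\le4q|T_c\cap L|\,\|h_c\| .$$

The map $d_i$ is a difference of two normalized partial traces, so it at most doubles the norm. It also annihilates operators that act trivially on $i$. Therefore $\|d_iG\|\le8q\gamma_i\le16qM/\ell$ for $i\in L$, and

$$\|V(G)\|\le\nu:=256q^2M^2/\ell .$$

*The two cases.* Put $\beta=\mu M/(16\nu)$, and start from the state $\frac12(\omega_{\beta G}+I/\chi)$. Each coefficient of $\beta G$ has modulus at most $2\beta qkM=O(N)$, so the preparation takes polynomial time. Fix a ground state.

If $\langle G\rangle>\mu M/4$, the exponent in (8) is at least

$$\frac{\beta\mu M}4-2\beta^2\nu=\frac{\mu^2M^2}{128\nu}=\frac{\ell(\mu\lambda)^{2/3}}{32}.$$

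Otherwise Lemma 5 applies. Since $\ln(1/q)\ge2\lambda/3$, its exponent is at least $\ell(\mu\lambda)^{2/3}/96$.

In both cases the initial state has weight at least

$$\frac q{4\chi}\exp\frac{N(\mu\lambda)^{2/3}}{384k}$$

on $[E_0,E_0+\mu M/2]$. Lemma 6 completes the proof. ∎

### D. Proof of Theorem 3(c)

Let the noise of Lemma 5 act on all qubits, with $q=\sqrt{\mu/\lambda}/(32k)$. A string $P$ on $|P|$ qubits has coefficient $-[1-(1-2q)^{|P|}]J_P$ in $G$. Its modulus is at most $2qk|J_P|$. Put

$$X=\beta\left(\frac G{2qk}-H\right),\qquad\beta=\frac1{256kg}.$$

Then $\tau(X)=0$ and $g(X)\le2\beta g\le1/(16\sqrt k)$. By Lemma 4,

$$2v(X)\le8\beta^2v(H)\le128\beta^2kg|E_0|=\tfrac12\beta|E_0| .$$

In a ground state, the exponent in (9) is therefore at least $\beta\langle G\rangle/(4qk)$.

If $\langle G\rangle>\mu Ng/4$, this exponent exceeds

$$\frac{\mu N}{4096\,qk^2}=\frac{N\sqrt{\mu\lambda}}{128k}.$$

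Otherwise Lemma 5 applies with $\ell=N$. Since $\ln(1/q)\ge\lambda/2$, its exponent is at least $Nq\lambda/4=N\sqrt{\mu\lambda}/(128k)$.

Apply Lemma 6 to $\frac12(\widetilde\omega_X+I/\chi)$. The preparation time reduces the gain by $O(\log^2N)$. ∎
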